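\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\VV}{\mathcal V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{\bf Stability of the strong Liouville property for nonlocal equations on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative harmonic functions for conductances comparable to a symmetric measure on a finitely generated group, assuming only that the measure has a finite moment of some positive order. On $\Z^d$, and on every virtually abelian group, we prove that these functions are constant, although the local Harnack inequality may fail. On every other finitely generated group we construct a nonconstant one, with ellipticity ratio arbitrarily close to $1$.
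\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group with identity $e$ and word length $|\cdot|$. We study nonnegative solutions of the nonlocal equation
\begin{equation}\label{eq:main}
\LL_cu(x):=\sum_{y\in G}c(x,y)\big(u(y)-u(x)\big)=0\quad\text{in $G$}.
\end{equation}
The conductances are symmetric, $c(x,y)=c(y,x)$, and satisfy
\begin{equation}\label{eq:ell}
\mu(x^{-1}y)\le c(x,y)\le\Lambda\,\mu(x^{-1}y)\quad\text{for all $x,y\in G$}.
\end{equation}
Here $\Lambda\ge1$, and $\mu$ is a \emph{step measure}, that is, a finite symmetric measure whose support generates $G$. Our only further assumption is that
\begin{equation}\label{eq:mom}
\sum_{z\in G}|z|^\gamma\mu(z)<+\infty\quad\text{for some $\gamma>0$}.
\end{equation}
Thus $\mu$ may be lacunary or carried by a few subgroups, and it need not scale in any way. We say that \eqref{eq:main} has the \emph{strong Liouville property} if all its nonnegative solutions are constant.

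For $\Lambda=1$ the property holds on abelian groups by the theorem of Choquet and Deny \cite{CD}, and on nilpotent groups by the theorem of Margulis \cite{Ma}. See \cite{CKSWZ} for the passage to all groups of polynomial growth, and \cite{GK} for L\'evy operators in $\mathbb R^d$. These results allow every step measure, but their proofs use translation invariance. For $\Lambda>1$ the standard route is that of Moser \cite{Mo}, through a scale invariant Harnack inequality. It is available for finitely supported $\mu$ on groups of polynomial growth \cite{De}, for $\mu(z)$ comparable to $|z|^{-d-\alpha}$ on $\Z^d$ \cite{BL}, and for finite variance kernels on $\Z^d$ under an additional regularity assumption \cite{BK}. In general the route is closed. Bass and Kumagai \cite{BK} show that the Harnack inequality can fail on $\Z^d$ for a kernel of finite variance, and it also fails for stable jumps along the coordinate axes \cite{BC}. For several classes of such kernels there are weak Harnack inequalities and H\"older estimates \cite{BK,CKSWZ,DK}. These show that bounded solutions are constant, but they do not control a solution that is only bounded from below.

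This leaves the question whether the theorems of Choquet--Deny and Margulis survive a bounded change of the conductances. There is no general principle to appeal to, since T. Lyons \cite{Ly} showed that such a change can destroy the Liouville properties of a graph. To our knowledge the question was open even for $G=\Z^d$ and $\mu$ of finite variance. We answer it for the class \eqref{eq:ell}--\eqref{eq:mom}: \emph{every equation in this class has the strong Liouville property if and only if $G$ is virtually abelian}. So the Choquet--Deny theorem is stable and the theorem of Margulis is not. The stability problem for bounded harmonic functions under a change of finite generating set (see \cite{Gy}) is a different question, which we do not address.

In Section 3 we prove a weak Harnack inequality whose constants do not depend on the scale. The difficulty is that word balls have no relation to a general $\mu$, and a volume doubling property may fail at many scales. We work only at times $T$ at which $t^Dq_t(e)$ reaches a record, where $q_t$ is the heat kernel of $\mu$, and we measure distance by $q_T$ itself. Related choices of scale appear in \cite{Kl}, and embeddings by the heat flow in \cite{LP}. In this geometry we use De Giorgi's iteration \cite{DG} and Moser's logarithmic estimate \cite{Mo}. Their nonlocal forms, and the bound for the tail of a supersolution by its infimum, follow the ideas of \cite{Ka,DKP}.

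Section 4 contains our first main result. Its full form, Theorem \ref{thm:liouville}, covers countable groups.

\begin{theorem}\label{thm:intro1}
Let $G$ be virtually abelian, for example $G=\Z^d$, and assume \eqref{eq:ell} and \eqref{eq:mom}. Then every nonnegative solution of \eqref{eq:main} is constant.
\end{theorem}

The reason is that the Harnack inequality, which may fail for solutions in a ball, holds for solutions in the whole group. To see this we compare $u(x)$ with its minimum $m(x)$ over a ball around $x$. In an abelian group a jump carries a ball onto a ball of the same radius. This allows us to bound the nonlocal tail of the function $m$ by $m$ itself. The tail of $u$ is then controlled by $\Phi=\sup u/m$, and an interior estimate gives $\Phi\le C+\Phi/2$.

The converse is proved in Section 5; see Theorem \ref{thm:counter} for the full result.

\begin{theorem}\label{thm:intro2}
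Suppose that $G$ is not virtually abelian. For every $\Lambda>1$ and $0<\gamma<1/4$ there are a step measure $\mu$ and conductances $c$ satisfying \eqref{eq:ell} and \eqref{eq:mom} such that \eqref{eq:main} has a positive nonconstant solution. On the Heisenberg groups $H_{2k+1}(\Z)$ with $k\ge5$ one can take $\gamma=2$.
\end{theorem}

We start from a Green potential and move its source to infinity by adding rare long jumps. Gou\"ezel \cite{Go} used such jumps to produce irregular Martin kernels on hyperbolic groups, and our choice of jumps is a variant of the switching elements of Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}. On a nilpotent group there is an additional obstacle, because each move spreads the source along the center. We cancel this spreading exactly by raising finitely many conductances at each step.

Section 2 fixes the notation. Sections 3 and 4 give the proof of Theorem \ref{thm:intro1}, and Section 5, which is independent of them, gives the proof of Theorem \ref{thm:intro2}. The Appendix proves the Poincar\'e inequality used in Section 3.

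\section{Notation and definitions}

Until the end of Section 4, $G$ is any countable group, $\mu$ is a step measure, and $c$ is symmetric and satisfies \eqref{eq:ell}. We write $|E|$ for the cardinality of a set $E$ and $\delta_x$ for the indicator function of $\{x\}$. We set $f^+=\max\{f,0\}$ and $\tau_af(x)=f(a^{-1}x)$. The norms $\|\cdot\|_p$ and the product $\langle\cdot,\cdot\rangle$ refer to counting measure. A sequence tends to infinity if it eventually leaves every finite set.

The operator $\LL_c$ is bounded and self-adjoint on $\ell^2(G)$. If $u\ge0$, then $\LL_cu(x)$ is defined in $(-\infty,+\infty]$. We put
\[
\EE_c(f,g):=\frac12\sum_{x,y}c(x,y)\big(f(x)-f(y)\big)\big(g(x)-g(y)\big),\qquad \EE_c(f):=\EE_c(f,f).
\]
Then $\EE_c(f,g)=\langle-\LL_cf,g\rangle$ when $f$ is bounded and $g$ has finite support. For $c(x,y)=\mu(x^{-1}y)$ we use the subscript $\mu$ in place of $c$. Left translations preserve \eqref{eq:ell}, so an estimate proved around $e$ holds around every point.

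If $u\ge0$ and $\LL_cu\le\kappa u$ in $G$, then $\mu(z)u(xz)\le(\Lambda\mu(G)+\kappa)u(x)$. Writing $y$ as a product of elements of the support of $\mu$, we get
\begin{equation}\label{eq:crude}
u(xy)\le C_y\,u(x)\quad\text{for all $x,y\in G$},
\end{equation}
where $C_y$ depends only on $y$, $\mu$, $\Lambda$ and $\kappa$. In particular either $u\equiv0$ or $u>0$.

Let $X_t$ be the continuous time random walk with generator $\LL_\mu$, started at $e$, and let $q_t$ be its law. The semigroup $P_t=e^{t\LL_\mu}$ has kernel $q_t(x^{-1}y)$. Since $P_t$ is positive semidefinite, $q_t(x)=q_t(x^{-1})\le q_t(e)$. By the spectral theorem $t\mapsto q_t(e)$ is nonincreasing and convex.

\begin{definition}\label{def:reg}
Let $D\ge1$. A time $T>0$ is $D$-regular if
\[
q_t(e)\le(T/t)^Dq_T(e)\quad\text{for all $0<t\le T$}.
\]
For such a time we set
\[
V:=\frac1{q_T(e)},\qquad \rho(x):=\big(1-Vq_T(x)\big)^{1/2},\qquad B_r:=\{x\in G:\rho(x)\le r\}.
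\]
\end{definition}

We have $\rho(x^{-1}y)^2=\frac V2\|P_{T/2}(\delta_x-\delta_y)\|_2^2$. Hence $\rho(e)=0$, $\rho(x^{-1})=\rho(x)\le1$ and $\rho(xy)\le\rho(x)+\rho(y)$.

\section{A weak Harnack inequality}

In this section $T$ is a $D$-regular time. Unless we say otherwise, $C$ denotes constants that depend only on $D$ and $\Lambda$. We first record the properties of the balls $B_r$.

\begin{lemma}\label{lem:geom}
Let $0<r\le1$.
\begin{itemize}
\item[(i)] $\sum_z\mu(z)\rho(z)^2\le D/T$.
\item[(ii)] $\PP(X_s\notin B_r\text{ for some }s\le t)\le Dt/(r^2T)$ for all $t>0$.
\item[(iii)] $|B_{1/2}|\le\frac43V$ and $|B_r|\ge\frac12\big(r^2/(2D)\big)^DV$.
\item[(iv)] If $f$ vanishes outside a set $E$ with $|E|\le V/2$, then
$\|f\|_2^2\le2T\big(2|E|/V\big)^{1/D}\EE_\mu(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Definition \ref{def:reg}, the derivative of $t^Dq_t(e)$ at $t=T$ is nonnegative, that is, $-V\partial_Tq_T(e)\le D/T$. The operator $-\LL_\mu P_T$ is positive semidefinite and has constant diagonal. Therefore, for every $x$,
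\[
\LL_\mu(\rho^2)(x)=V\langle-\LL_\mu P_T\delta_e,\delta_x\rangle\le V\langle-\LL_\mu P_T\delta_e,\delta_e\rangle=-V\partial_Tq_T(e)\le D/T.
\]
At $x=e$ this is (i). It also shows that $\rho(X_t)^2-Dt/T$ is a supermartingale. Stopping it on leaving $B_r$ gives (ii).

On $B_{1/2}$ we have $q_T\ge3/(4V)$, which gives the first part of (iii). For the second part take $t=r^2T/(2D)$. By (ii),
\[
\tfrac12\le\PP(X_t\in B_r)\le|B_r|q_t(e)\le|B_r|(2D/r^2)^D/V.
\]

For (iv), the spectral theorem gives
\[
\|f\|_2^2\le\langle P_tf,f\rangle+t\EE_\mu(f)\le q_t(e)|E|\,\|f\|_2^2+t\EE_\mu(f).
\]
We may assume $E\neq\emptyset$. For $t=T(2|E|/V)^{1/D}\le T$ we have $q_t(e)|E|\le1/2$, and (iv) follows.
\end{proof}

For $0<r<r'\le1/2$ we call $\eta=\min\{1,(r'-\rho)^+/(r'-r)\}$ the cutoff for $B_r\subset B_{r'}$. It has finite support, and Lemma \ref{lem:geom}(i) yields
\begin{equation}\label{eq:cutoff}
\sum_yc(x,y)\big(\eta(x)-\eta(y)\big)^2\le\frac{\Lambda D}{(r'-r)^2T}\quad\text{for all $x\in G$}.
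\end{equation}

\begin{theorem}\label{thm:poincare}
There is $r_0\in(0,1/8]$, depending only on $D$, such that every function $f$ satisfies
\[
\sum_{x,y\in B_{r_0}}\big(f(x)-f(y)\big)^2\le2VT\sum_{x,y\in B_{1/4}}\mu(x^{-1}y)\big(f(x)-f(y)\big)^2.
\]
\end{theorem}

\begin{proof}
See the Appendix.
\end{proof}

\begin{lemma}\label{lem:DG}
Let $0<r\le1/2$, $C_0\ge1$ and $0<\delta<1$. There is $\theta>0$, depending only on $r$, $C_0$, $\delta$, $D$ and $\Lambda$, with the following property. If $v:G\to[0,1]$ satisfies
\[
-\LL_cv\le C_0/T\quad\text{in $B_r\cap\{v>0\}$},\qquad|B_r\cap\{v>0\}|\le\theta V,
\]
then $v\le\delta$ in $B_{r/2}$.
\end{lemma}

\begin{proof}
For $j\ge0$ let
\[
k_j=\delta(1-2^{-j}),\qquad s_j=\tfrac r2(1+2^{-j}),\qquad E_j=B_{s_j}\cap\{v>k_j\},\qquad a_j=|E_j|/V.
\]
Let $w=(v-k_j)^+$ and let $\eta$ be the cutoff for $B_{s_{j+1}}\subset B_{s_j}$. The function $\eta w$ vanishes outside $E_j$, and $-\LL_cw\le-\LL_cv\le C_0/T$ in $E_j$. Expanding the squares, we find
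\[
\EE_c(\eta w)=\langle-\LL_cw,\eta^2w\rangle+\frac12\sum_{x,y}c(x,y)w(x)w(y)\big(\eta(x)-\eta(y)\big)^2.
\]
A term of the last sum vanishes unless $x$ or $y$ lies in $E_j$. Since $0\le w\le1$, \eqref{eq:cutoff} gives
\[
\EE_\mu(\eta w)\le\EE_c(\eta w)\le\big(C_0+4^{j+2}r^{-2}\Lambda D\big)|E_j|/T.
\]
On $E_{j+1}$ we have $\eta w\ge\delta2^{-j-1}$. If $\theta\le1/2$, Lemma \ref{lem:geom}(iv) therefore yields
\[
a_{j+1}\le C'16^ja_j^{1+1/D},
\]
where $C'$ depends only on $r$, $C_0$, $\delta$, $D$ and $\Lambda$. If also $C'\theta^{1/D}\le16^{-D}$, then $a_j\le16^{-Dj}\theta$ by induction. The set $B_{r/2}\cap\{v>\delta\}$ lies in every $E_j$, so it is empty.
\end{proof}

\begin{theorem}\label{thm:wh}
Let $u>0$ in $G$ and $\LL_cu\le u/T$ in $B_{1/2}$. Put $m=\min_{B_{r_0/2}}u$. Then
\begin{equation}\label{eq:wh}
|B_{r_0}\cap\{u>Km\}|\le\frac{CV}{(\log K)^2}\quad\text{for all $K>1$}.
\end{equation}
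Moreover, for every $\kappa>0$ there is $K\ge1$, depending only on $\kappa$, $D$ and $\Lambda$, such that every set $E\subset B_{r_0}$ with $|E|\ge\kappa V$ satisfies
\begin{equation}\label{eq:tail}
\sum_z\mu(z)\Big(\min_{Ez}u-Km\Big)^+\le\frac{Km}T.
\end{equation}
\end{theorem}

\begin{proof}
Let $\eta$ be the cutoff for $B_{1/4}\subset B_{1/2}$. By the symmetry of $c$,
\[
\frac12\sum_{x,y}c(x,y)\left(\eta(x)\sqrt{\frac{u(y)}{u(x)}}-\eta(y)\sqrt{\frac{u(x)}{u(y)}}\right)^2=\sum_x\eta(x)^2\frac{\LL_cu(x)}{u(x)}+\EE_c(\eta)\le\frac{CV}T.
\]
All sums converge absolutely, because $\eta$ has finite support and $\LL_cu$ is finite there. The inequality follows from \eqref{eq:cutoff} and Lemma \ref{lem:geom}(iii). We keep the terms with $x\in B_{1/4}$ and $u(y)\ge u(x)$. For these $\eta(x)=1\ge\eta(y)$, so
\begin{equation}\label{eq:log}
\sum_{x\in B_{1/4}}\sum_{y\in G}\mu(x^{-1}y)\frac{\big((u(y)-u(x))^+\big)^2}{u(x)u(y)}\le\frac{CV}T.
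\end{equation}
Since $(\log s)^2\le(s-1)^2/s$ for $s>0$, Theorem \ref{thm:poincare} gives
\[
\sum_{x,y\in B_{r_0}}\big(\log u(x)-\log u(y)\big)^2\le CV^2.
\]
Let $\log\bar u$ be the average of $\log u$ over $B_{r_0}$. By Lemma \ref{lem:geom}(iii) and Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
\big|B_{r_0}\cap\{|\log(u/\bar u)|>s\}\big|\le CV/s^2\quad\text{for all $s>0$}.
\end{equation}

Let $v=(1-u/(\epsilon\bar u))^+$ with $0<\epsilon<1$. In $B_{r_0}\cap\{v>0\}$ we have $-\LL_cv\le\LL_cu/(\epsilon\bar u)\le1/T$. By \eqref{eq:cheb} we can fix $\epsilon=\epsilon(D,\Lambda)$ so that Lemma \ref{lem:DG} applies with $r=r_0$, $C_0=1$ and $\delta=1/2$. It gives $m\ge\epsilon\bar u/2$. For $K\ge4/\epsilon^2$, the inequality $u>Km$ now implies $\log(u/\bar u)>\frac12\log K$, and \eqref{eq:wh} follows from \eqref{eq:cheb}. For smaller $K$ it follows from $|B_{r_0}|\le\frac43V$.

To prove \eqref{eq:tail}, use \eqref{eq:wh} to choose $K_1=K_1(\kappa,D,\Lambda)$ such that $E'=E\cap\{u\le K_1m\}$ has at least $\kappa V/2$ points. Since $((s-1)^+)^2/s\ge(s-2)^+$, for $x\in E'$ and $z\in G$ we have
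\[
\frac{\big((u(xz)-u(x))^+\big)^2}{u(x)u(xz)}\ge\Big(\frac{u(xz)}{u(x)}-2\Big)^+\ge\frac{(\min_{Ez}u-2K_1m)^+}{K_1m}.
\]
We multiply by $\mu(z)$, sum over $x\in E'$ and $z\in G$, and apply \eqref{eq:log}.
\end{proof}

\section{A Liouville theorem}

In this section $G$ has an abelian subgroup $A$ of finite index. We fix a finite set $F$ with $G=AF$. If $G$ is abelian we take $A=G$ and $F=\{e\}$, and then the condition on $F$ in the next theorem always holds.

\begin{theorem}\label{thm:harnack}
Let $T$ be a $D$-regular time such that $F\subset B_{r_0/8}$. If $u\ge0$ and $|\LL_cu|\le u/T$ in all of $G$, then
\[
u(x)\le Cu(y)\quad\text{whenever $x^{-1}y\in B_{r_0/2}$},
\]
where $C$ depends only on $D$, $\Lambda$ and the index $[G:A]$.
\end{theorem}

\begin{proof}
We may assume $u>0$. Put
\[
r=r_0/2,\qquad m(x)=\min_{xB_r}u,\qquad\Phi=\sup_{x\in G}\frac{u(x)}{m(x)}.
\]
The set $B_r$ is finite, so $\Phi<+\infty$ by \eqref{eq:crude}. We have to show that $\Phi\le C$.

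\smallskip
\emph{Step 1: the tail of $m$.} Let $E=A\cap B_{r/2}$. Some left coset of $A$ contains at least $|B_{r/4}|/[G:A]$ points of $B_{r/4}$. Multiplying them on the left by the inverse of one of them, we obtain distinct points of $E$. By Lemma \ref{lem:geom}(iii), $|E|\ge\kappa V$ with $\kappa>0$ depending only on $D$ and $[G:A]$.

Let $z\in G$ and write $z=as$ with $a\in A$ and $s\in F$. For $b\in E$ we have $z^{-1}bz=s^{-1}bs\in B_r$. Thus
\begin{equation}\label{eq:commute}
Ez\subset zB_r\quad\text{for every $z\in G$},
\end{equation}
and so $\min_{xEz}u\ge m(xz)$. Applying \eqref{eq:tail} to $u(x\,\cdot)$, we get
\begin{equation}\label{eq:mtail}
\sum_z\mu(z)\big(m(xz)-Km(x)\big)^+\le\frac{Km(x)}T\quad\text{for all $x\in G$},
\end{equation}
with $K\ge1$ depending only on $D$, $\Lambda$ and $[G:A]$. This remains true if we increase $K$. If $y\in xB_r$, then $yB_r$ is a subset of $xB_{r_0}$ with at least $\kappa V$ points. By \eqref{eq:wh} we can therefore increase $K$ so that also
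\begin{equation}\label{eq:mslow}
m(y)\le Km(x)\quad\text{for all $x\in G$ and $y\in xB_r$}.
\end{equation}

\emph{Step 2: the bound for $\Phi$.} We estimate $u(x)/m(x)$ at an arbitrary point $x$. After a left translation and a normalization we have $x=e$ and $m(e)=1$. Let $M=K^2\Phi$ and $y\in B_r$. By \eqref{eq:mslow}, $m(y)\le K$, and hence $u(y)\le M$. By \eqref{eq:mtail} at the point $y$,
\begin{equation}\label{eq:utail}
\sum_z\mu(z)\big(u(yz)-M\big)^+\le\Phi\sum_z\mu(z)\big(m(yz)-Km(y)\big)^+\le\frac MT.
\end{equation}
For a number $K_2>1$ to be chosen, let
\[
v=\min\big\{1,(u-K_2)^+/M\big\}.
\]
Then $Mv\ge u-K_2-(u-M)^+$ in $G$. At a point $y\in B_r\cap\{v>0\}$ we have $Mv(y)=u(y)-K_2$, so \eqref{eq:utail} gives
\[
M\LL_cv(y)\ge\LL_cu(y)-\Lambda\sum_z\mu(z)\big(u(yz)-M\big)^+\ge-(1+\Lambda)\frac MT.
\]
Let $\theta$ be given by Lemma \ref{lem:DG} for this $r$, for $C_0=1+\Lambda$ and for $\delta=1/(2K^2)$. By \eqref{eq:wh} we can choose $K_2$, depending only on $D$, $\Lambda$ and $[G:A]$, so that $|B_r\cap\{u>K_2\}|\le\theta V$. The lemma gives $v(e)\le\delta$, and therefore $u(e)\le K_2+\Phi/2$.

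Since the point $x$ was arbitrary, $\Phi\le K_2+\Phi/2$. As $\Phi$ is finite, $\Phi\le2K_2$.
\end{proof}

\begin{theorem}\label{thm:liouville}
Let $G$ be a countable virtually abelian group and let $\mu$ be a step measure such that
\begin{equation}\label{eq:poly}
\sup_{t>0}t^Dq_t(e)=+\infty\quad\text{for some $D\ge1$}.
\end{equation}
If $c$ satisfies \eqref{eq:ell}, then every nonnegative solution of \eqref{eq:main} is constant. Condition \eqref{eq:poly} holds whenever $G$ is finitely generated and $\mu$ satisfies \eqref{eq:mom}.
\end{theorem}

\begin{proof}
Let $T_n$ maximize $t^Dq_t(e)$ over $[0,n]$. Each $T_n$ is $D$-regular, and $T_n\to+\infty$ by \eqref{eq:poly}. Let $\rho_n$ be the corresponding function $\rho$. By Lemma \ref{lem:geom}(i), $\rho_n\to0$ pointwise on the support of $\mu$, and hence on $G$ by subadditivity.

Let $u\ge0$ solve \eqref{eq:main}, and let $x,y\in G$. For large $n$, Theorem \ref{thm:harnack} applies to $u-\inf u$ at time $T_n$ and gives
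\[
u(x)-\inf u\le C\big(u(y)-\inf u\big).
\]
The constant does not depend on $x$ or $y$. Taking the infimum over $y$, we see that $u$ is constant.

Now let $G$ be finitely generated and assume \eqref{eq:mom}, where we may take $\gamma\le1$. Then $|\cdot|^\gamma$ is subadditive, so $\mathbb E|X_t|^\gamma\le C_\mu t$ with $C_\mu=\sum|z|^\gamma\mu(z)$. Thus $X_t$ lies in $\Omega_t=\{x:|x|^\gamma\le2C_\mu t\}$ with probability at least $1/2$. By the Cauchy--Schwarz inequality, $q_{2t}(e)=\|q_t\|_2^2\ge1/(4|\Omega_t|)$. Since $G$ has polynomial growth, \eqref{eq:poly} holds for large $D$.
\end{proof}

For kernels of finite variance we obtain a Harnack inequality on Euclidean balls of every radius. The example in \cite{BK} shows that it would not be enough to impose the equation on a ball of comparable radius.

\begin{corollary}
Let $G=\Z^d$, and assume \eqref{eq:ell} and \eqref{eq:mom} with $\gamma=2$. If $R\ge1$, $u\ge0$ and $|\LL_cu|\le R^{-2}u$ in $\Z^d$, then $u(x)\le Cu(y)$ for $|x-y|\le R$, where $C$ depends only on $\mu$ and $\Lambda$.
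\end{corollary}

\begin{proof}
By the local limit theorem, $q_t(0)$ is comparable to $(1+t)^{-d/2}$. By convexity, $-t\partial_tq_t(0)\le2q_{t/2}(0)\le Dq_t(0)$ for some $D=D(\mu)$. So $t^Dq_t(0)$ is nondecreasing, and every time is $D$-regular. For $T=R^2$, Lemma \ref{lem:geom}(i) and subadditivity give $\rho(z)\le C|z|/R$. For large $R$ we can therefore join $x$ to $y$ by a bounded number of steps in $B_{r_0/2}$ and apply Theorem \ref{thm:harnack}. For bounded $R$ we use \eqref{eq:crude}.
\end{proof}

\section{Existence of a nonconstant solution}

In this section $G$ is finitely generated and not virtually abelian. Let $N$ be the normal subgroup of elements whose centralizer has finite index, and let $\pi:G\to Q:=G/N$ be the quotient map. A finitely generated subgroup of $N$ is virtually abelian, since its center is the intersection of the centralizers of its generators. This has two consequences. First, $N$ is amenable. Second, $Q$ is infinite, for otherwise $N$ would be finitely generated and $G$ would be virtually abelian.

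We fix $d\ge1$ such that the word ball of radius $n$ in $Q$ has at least a constant times $n^d$ elements. The choice $d=1$ is always possible. We also fix $0<\gamma<d/4$ and $\Lambda>1$. Constants may now depend on all these data.

We use three classical facts. In the last two, conductances are symmetric functions with bounded row sums on a countable set, and $p^c_t(x,y)$ is the kernel of $e^{t\LL_c}$.
\begin{itemize}
\item[(F1)] If a finitely generated group has volume growth at least of order $n^d$, then every symmetric, finitely supported, generating probability measure $\sigma$ satisfies $\sigma^{*2n}(e)\le Cn^{-d/2}$ (Varopoulos; see \cite{VSC}).
\item[(F2)] The bound $\sup_xp^c_t(x,x)\le Ct^{-\nu}$ for all $t>0$ is equivalent, with constants depending only on each other and on $\nu$, to the Nash inequality $\|f\|_2^{2+2/\nu}\le C'\EE_c(f)\|f\|_1^{2/\nu}$ \cite{CKS}. So if it holds for $c_0$, then it holds uniformly for all $c\ge c_0$.
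\item[(F3)] The quantity $\int_0^\infty p_t^c(x,x)\,dt$ equals the supremum of $2f(x)-\EE_c(f)$ over finitely supported $f$. In particular it is nonincreasing in $c$ (Rayleigh's principle).
\end{itemize}

\begin{lemma}\label{lem:base}
There are $\nu>2$ and a step measure $\mu_0$ on $G$ with a finite moment of order $\gamma$ such that the heat kernels of $\mu_0$ on $G$ and of its image $\pi\mu_0$ on $Q$ are bounded by $Ct^{-\nu}$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the uniform probability measure on a finite symmetric generating set of $G$. If $d>4$, let $\alpha=1$. Otherwise choose $\alpha\in(\gamma,d/4)$. Write $1-(1-s)^\alpha=\sum_{n\ge1}w_ns^n$ and put $\mu_0=\sum_nw_n\sigma^{*n}$. For $\alpha=1$ this is $\sigma$. For $\alpha<1$ we have $0<w_n\le Cn^{-1-\alpha}$. In both cases the moment of order $\gamma$ is finite.

On $Q$ we have $-\LL_{\pi\mu_0}=(-\LL_{\pi\sigma})^\alpha$. By (F1), the spectral measure $\omega$ of $-\LL_{\pi\sigma}$ at $\delta_e$ satisfies $\int(1-s)^{2n}d\omega(s)\le Cn^{-d/2}$, and hence $\omega([0,s])\le Cs^{d/2}$. So the heat kernel of $\pi\mu_0$ is at most $\int e^{-ts^\alpha}d\omega(s)\le Ct^{-\nu}$, where $\nu=d/(2\alpha)>2$. It is obtained from the heat kernel of $\mu_0$ by summing over cosets of $N$, so the same bound holds on $G$.
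\end{proof}

For conductances $c(x,y)\ge\mu_0(x^{-1}y)$ we define the Green kernel and operator by
\[
\Gamma_c(x,y)=\int_0^\infty p_t^c(x,y)\,dt,\qquad\GG_cf(x)=\langle\Gamma_c(x,\cdot),f\rangle.
\]
We have $\|\Gamma_c(x,\cdot)\|_2^2=\int_0^\infty t\,p_t^c(x,x)\,dt$. By (F2) and $\nu>2$, there is a constant $C_1$, independent of $c$, such that
\begin{equation}\label{eq:green}
\|\GG_cf\|_2\le C_1\|f\|_1,\qquad\|\GG_cf\|_\infty\le C_1\|f\|_2.
\end{equation}
Since $-\LL_c\Gamma_c(x,\cdot)=\delta_x$, we have $-\LL_c\GG_cf=f$ for $f\in\ell^1$ and $-\GG_c\LL_ch=h$ for $h\in\ell^2$. Taking $h=\GG_{c'}f$ for a second family of such conductances $c'$, we obtain
\begin{equation}\label{eq:res}
\GG_{c'}f=\GG_cf+\GG_c(\LL_{c'}-\LL_c)\GG_{c'}f\quad\text{for $f\in\ell^1(G)$}.
\end{equation}

Let $\mu\ge\mu_0$ be a step measure. The sums of $\Gamma_\mu(e,\cdot)$ over the cosets of $N$ form the Green function of $\pi\mu$, which lies in $\ell^2(Q)$ by the same argument. We extend functions on $N$ by zero and set
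\[
\KK_\mu f:=(\GG_\mu f)|_N,\qquad M_\mu:=\sum_{n\in N}\Gamma_\mu(e,n),\qquad\lambda:=\sqrt\Lambda\,M_{\mu_0}.
\]
Then $\KK_\mu$ is a convolution operator of norm $M_\mu$ on $\ell^1(N)$. By (F3) on $Q$, the number $M_\mu$ is nonincreasing in $\mu$. In particular $M_\mu\le M_{\mu_0}<\lambda$.

Since $N$ is amenable, some finite set $S\subset N$ satisfies $\langle\KK_{\mu_0}1_S,1_S\rangle>\Lambda^{-1/2}M_{\mu_0}|S|$. The largest eigenvalue of the positive symmetric matrix $(\Gamma_{\mu_0}(n,n'))_{n,n'\in S}$ is then greater than $\lambda/\Lambda$. We fix a positive eigenvector $\phi$ for this eigenvalue and extend it by zero.

\begin{definition}
A pair $(\mu,c)$ is admissible if $\mu\ge\mu_0$ is a step measure, $c$ is symmetric and satisfies \eqref{eq:ell}, $c(x,y)=\mu(x^{-1}y)$ for all but finitely many $(x,y)$, and
\begin{equation}\label{eq:open}
\Lambda\KK_\mu\phi>\lambda\phi\quad\text{on $S$}.
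\end{equation}
\end{definition}

The measure $\mu_0$ with $c_0(x,y)=\mu_0(x^{-1}y)$ is an admissible pair. For an admissible pair we define
\[
W_\mu:=\sum_{i\ge0}\lambda^{-i}\KK_\mu^i\phi\in\ell^1(N),\qquad\beta:=\frac{\phi}{W_\mu-\phi}\ \text{ on $S$},\qquad\beta:=0\ \text{ on $G\setminus S$}.
\]
By \eqref{eq:open}, $W_\mu-\phi\ge\sum_{i\ge1}\Lambda^{-i}\phi=\phi/(\Lambda-1)$. Also $\KK_\mu W_\mu=\lambda(W_\mu-\phi)$. Hence
\begin{equation}\label{eq:eigen}
0\le\beta\le\Lambda-1,\qquad(1+\beta)\KK_\mu W_\mu=\lambda W_\mu\quad\text{on $N$}.
\end{equation}
Finally, for $a\in G$ we set
\[
U(\mu,c,a):=\GG_c\tau_aW_\mu.
\]
This function is positive, lies in $\ell^2(G)$, and solves $\LL_cU=0$ outside the coset $aN$. We will move that coset to infinity using the jumps given by the next lemma.

\begin{lemma}\label{lem:jumps}
Let $0\le h\in\ell^2(Q)$. There are $g_j\in G$ and $\epsilon_j>0$ such that, as $j\to\infty$:
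\begin{itemize}
\item[(i)] $\epsilon_j(1+|g_j|^\gamma)\to0$ and $h(\pi g_j)/\epsilon_j\to0$;
\item[(ii)] for each $s\in N$, $g_j^{-1}sg_j=s$ for all large $j$;
\item[(iii)] for each $s\notin N$, $g_j^{-1}sg_j\to\infty$;
\item[(iv)] for each $s\in G$, $g_j^{-1}sg_j^{-1}\to\infty$. In particular $g_j\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F\subset G$ be finite and let $\delta>0$. It suffices to find $g$ and $\epsilon>0$ such that $\epsilon(1+|g|^\gamma)<\delta$, $h(\pi g)<\delta\epsilon$, $g$ commutes with $F\cap N$, and
\begin{equation}\label{eq:avoid}
g^{-1}(F\setminus N)g\cap F=\emptyset,\qquad g^{-1}Fg^{-1}\cap F=\emptyset.
\end{equation}

The centralizer $H$ of $F\cap N$ has finite index in $G$. So $H$ is finitely generated and $\pi H$ has finite index in $Q$. Let $l=|F|^2+1$ and choose $t_1,\dots,t_l\in H$ in distinct cosets of $N$. Let $Z_n$ be a lazy simple random walk on $H$. We show that, with probability tending to $1$, one of the $l$ candidates $t_iZ_n$ has all the required properties. They all commute with $F\cap N$.

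If $s\notin N$, its centralizer $H_s$ in $H$ has infinite index. The cosets $H_sZ_n$ form an irreducible symmetric Markov chain on an infinite set, so the probability of being in any given state tends to $0$. For each $s'\in G$, the set $\{g\in H:g^{-1}sg=s'\}$ is empty or is one such coset. Therefore
\begin{equation}\label{eq:escape}
\PP(Z_n^{-1}sZ_n=s')\to0\quad\text{for all $s\notin N$ and $s'\in G$}.
\end{equation}
Since $N$ is normal, the same holds with $t_iZ_n$ in place of $Z_n$. So with probability tending to $1$, all candidates satisfy the first condition in \eqref{eq:avoid}.

Now let $s,s'\in F$. Suppose that two different candidates $g=t_iZ_n$ and $tg$ both solve the equation $x^{-1}sx^{-1}=s'$, where $t=t_kt_i^{-1}\notin N$. Then $gs'g=s=tgs'tg$, which gives $g^{-1}tg=s't^{-1}(s')^{-1}$. By \eqref{eq:escape}, the probability of this tends to $0$. Thus, with probability tending to $1$, each pair $(s,s')$ excludes at most one candidate. As $l>|F|^2$, some candidate satisfies the second condition in \eqref{eq:avoid}.

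Finally, the Cauchy--Schwarz inequality and (F1) on $\pi H$ give
\[
\mathbb E\,h\big(\pi(t_iZ_n)\big)\le\|h\|_2\,\PP(\pi Z_{2n}=e)^{1/2}\le Cn^{-d/4},
\]
while $|t_iZ_n|\le Cn$. Take $\epsilon=n^{-\gamma'}$ with $\gamma<\gamma'<d/4$. By Markov's inequality, the two remaining conditions hold for all candidates with probability tending to $1$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $(\mu,c)$ be admissible and let $a\in G$. There are admissible pairs $(\mu_j,c_j)$ with $\mu_j\ge\mu$ and $c_j\ge c$, points $a_j\in G$ and numbers $\epsilon_j>0$ such that
\[
\sum_z(1+|z|^\gamma)\big(\mu_j(z)-\mu(z)\big)\to0,\qquad\pi a_j\to\infty,
\]
and
\[
\frac{U(\mu_j,c_j,a_j)}{\lambda\epsilon_j}\to U(\mu,c,a)\quad\text{pointwise in $G$}.
\]
\end{lemma}

\begin{proof}
Define $h(\pi g)=\sum_{y\in agN}\Gamma_c(e,y)>0$. The matrix $\LL_c-\LL_\mu$ has finitely many nonzero entries. By \eqref{eq:res}, $\Gamma_c(e,\cdot)=\GG_\mu f$ for a finitely supported $f$. So $h$ is a finite linear combination of translates of the Green function of $\pi\mu$, and $h\in\ell^2(Q)$.

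Take $g_j$ and $\epsilon_j$ from Lemma \ref{lem:jumps}, and put $a_j=ag_j$. Since $h>0$ and $h(\pi g_j)\to0$, we have $\pi a_j\to\infty$. With $\beta$ associated to $\mu$, define
\begin{align*}
\mu_j&=\mu+\epsilon_j(\delta_{g_j}+\delta_{g_j^{-1}}),\\
c_j(x,y)&=c(x,y)+\epsilon_j\big(1+\beta(a^{-1}x)\big)1_{\{y=xg_j\}}+\epsilon_j\big(1+\beta(a^{-1}y)\big)1_{\{x=yg_j\}}.
\end{align*}
By \eqref{eq:eigen}, $(\mu_j,c_j)$ has all the properties of an admissible pair except possibly \eqref{eq:open}. The statement about moments follows from Lemma \ref{lem:jumps}(i). We have $\LL_{c_j}=\LL_c+\epsilon_j\VV_j$, where
\[
\VV_jf(x)=\big(1+\beta(a^{-1}x)\big)\big(f(xg_j)-f(x)\big)+\big(1+\beta(a^{-1}xg_j^{-1})\big)\big(f(xg_j^{-1})-f(x)\big).
\]
The norm of $\VV_j$ on $\ell^2(G)$ is at most $4\Lambda$. We write $W=W_\mu$, $W_j=W_{\mu_j}$ and $U_j=\GG_{c_j}\tau_{a_j}W_j$.

\smallskip
\emph{Step 1: convergence of the sources.} By \eqref{eq:green} and \eqref{eq:res}, $\Gamma_{\mu_j}(e,\cdot)\to\Gamma_\mu(e,\cdot)$ pointwise. Since $M_{\mu_j}\le M_\mu$, the lemmas of Fatou and Scheff\'e show that the restrictions to $N$ converge in $\ell^1(N)$. Hence $\KK_{\mu_j}\to\KK_\mu$ in operator norm on $\ell^1(N)$, and $\|W_j-W\|_1\to0$. In particular \eqref{eq:open} holds for $\mu_j$ when $j$ is large, and we discard the other indices.

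\smallskip
\emph{Step 2: the profile of $U_j$.} Let $w=\GG_\mu W\in\ell^2(G)$, so that $\GG_\mu\tau_{a_j}W=\tau_{a_j}w$. By \eqref{eq:res},
\[
U_j-\tau_{a_j}w=\GG_{c_j}\Big[\tau_{a_j}(W_j-W)+\epsilon_j\VV_j\tau_{a_j}w+(\LL_c-\LL_\mu)\tau_{a_j}w\Big].
\]
Each term in the brackets tends to $0$ in $\ell^2(G)$. For the last one this holds because $\tau_{a_j}w\to0$ pointwise and $\LL_c-\LL_\mu$ has finitely many nonzero entries. By \eqref{eq:green},
\begin{equation}\label{eq:profile}
\|U_j-\tau_{a_j}w\|_\infty\to0.
\end{equation}

\emph{Step 3: the new jumps reproduce the old source.} Fix $s\in G$. The function $w$ vanishes at infinity, so \eqref{eq:profile} and Lemma \ref{lem:jumps} give
\begin{align*}
U_j(asg_j)&=w(g_j^{-1}sg_j)+o(1)\to1_N(s)w(s),\\
U_j(as)&=w(g_j^{-1}s)+o(1)\to0,\\
U_j(asg_j^{-1})&=w(g_j^{-1}sg_j^{-1})+o(1)\to0.
\end{align*}
Since $w=\KK_\mu W$ on $N$, it follows from \eqref{eq:eigen} that
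\[
\VV_jU_j(as)\to\big(1+\beta(s)\big)1_N(s)w(s)=\lambda W(s).
\]
The sequence $\VV_jU_j$ is bounded in $\ell^2(G)$ by \eqref{eq:green}. Hence it converges weakly to $\lambda\tau_aW$.

Using \eqref{eq:res} once more, for $x\in G$ we have
\[
\frac{U_j(x)}{\epsilon_j}=\frac{\GG_c\tau_{a_j}W_j(x)}{\epsilon_j}+\langle\Gamma_c(x,\cdot),\VV_jU_j\rangle.
\]
The second term tends to $\lambda\GG_c\tau_aW(x)=\lambda U(\mu,c,a)(x)$. By \eqref{eq:crude}, $\Gamma_c(x,y)\le C_x\Gamma_c(e,y)$ for all $y$. As $\tau_{a_j}W_j$ is supported in $ag_jN$, the first term is at most $C_x\|W_j\|_\infty h(\pi g_j)/\epsilon_j$, which tends to $0$.
\end{proof}

We now iterate Lemma \ref{lem:step}. A pointwise limit of nonnegative solutions of a nonlocal equation is in general only a supersolution, so we also keep control of the tails.

\begin{theorem}\label{thm:counter}
Let $G$ be finitely generated and not virtually abelian, and let $G/N$ have volume growth at least of order $n^d$, where $d\ge1$. For every $0<\gamma<d/4$ and $\Lambda>1$ there are a step measure $\mu$ with a finite moment of order $\gamma$ and symmetric conductances $c$ satisfying \eqref{eq:ell} such that \eqref{eq:main} has a positive nonconstant solution.
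\end{theorem}

\begin{proof}
The function $U(\mu_0,c_0,e)$ is positive and lies in $\ell^2(G)$, so it is not constant. Choose a positive multiple $u_0$ of it and points $x_0,x_1$ with $u_0(x_0)-u_0(x_1)=3$. Let $a_0=e$ and $F_0=\{x_0,x_1\}$.

Suppose that we have an admissible pair $(\mu_k,c_k)$, a positive multiple $u_k$ of $U(\mu_k,c_k,a_k)$, and a finite set $F_k$. By Lemma \ref{lem:step} we can choose $\mu_{k+1}\ge\mu_k$, $c_{k+1}\ge c_k$, $a_{k+1}$ and $u_{k+1}$ of the same kind such that
\[
\sum_z(1+|z|^\gamma)\big(\mu_{k+1}(z)-\mu_k(z)\big)\le2^{-k},\qquad|u_{k+1}-u_k|\le2^{-k-1}\ \text{ on $F_k$},\qquad a_{k+1}N\cap F_k=\emptyset.
\]
The last condition gives $\LL_{c_{k+1}}u_{k+1}=0$ on $F_k$. We then choose a finite set $F_{k+1}\supset F_k\cup\{x:|x|\le k\}$ such that
\[
\sum_{y\notin F_{k+1}}c_{k+1}(x,y)u_{k+1}(y)\le2^{-k}\quad\text{for all $x\in F_k$}.
\]

Let $\mu$, $c$ and $u\ge0$ be the pointwise limits. Then $\mu$ is a step measure with a finite moment of order $\gamma$, and \eqref{eq:ell} holds. We have $|u-u_k|\le2^{-k}$ on $F_k$. In particular $u(x_0)-u(x_1)\ge1$, so $u$ is not constant.

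Fix $x\in G$. For all large $k$ we have $x\in F_k$, and hence
\[
u_{k+1}(x)\sum_yc_{k+1}(x,y)=\sum_yc_{k+1}(x,y)u_{k+1}(y)\le\sum_yc(x,y)u(y)+2^{-k}\big(\Lambda\mu(G)+1\big).
\]
The left side tends to $u(x)\sum_yc(x,y)$. Fatou's lemma applied to the equality gives $\LL_cu(x)\le0$, and the inequality gives $\LL_cu(x)\ge0$. So $u$ solves \eqref{eq:main}, and it is positive by \eqref{eq:crude}.
\end{proof}

Taking $d=1$ gives the first statement of Theorem \ref{thm:intro2}. For $G=H_{2k+1}(\Z)$ the subgroup $N$ is the center and $G/N=\Z^{2k}$, so every $\gamma<k/2$ is allowed. This gives the second statement.

\begin{remark}
On a group of polynomial growth, \eqref{eq:mom} implies \eqref{eq:poly} by the argument in Theorem \ref{thm:liouville}. So Theorem \ref{thm:wh} holds at arbitrarily large times for our examples on the Heisenberg groups, and the weak Harnack inequality alone does not imply the strong Liouville property. The only step of Section 4 that is unavailable on these groups is the inclusion \eqref{eq:commute}.
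\end{remark}

\appendix
\section{Appendix}

We prove the Poincar\'e inequality by bounding a killed heat kernel from below near the diagonal.

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
Fix an integer $k\ge1$ with $64D\,4^D2^{-k}\le1/4$. Since $T$ is $D$-regular and $q_t(e)$ is nonincreasing,
\[
\prod_{i=k}^{2k-1}\frac{q_{2^{-i-1}T}(e)}{q_{2^{-i}T}(e)}\le\frac{q_{4^{-k}T}(e)}{q_T(e)}\le4^{kD}.
\]
So there is $t=2^{-i}T$ with $k\le i\le2k-1$ such that
\begin{equation}\label{eq:doubling}
q_{t/2}(e)\le4^Dq_t(e).
\end{equation}

For $b\in G$, the function $\varphi(s)=q_s(e)-q_s(b)=\frac12\langle P_s(\delta_e-\delta_b),\delta_e-\delta_b\rangle$ is the Laplace transform of a nonnegative measure. Write $t=(1-\vartheta)t/2+\vartheta T$, where $\vartheta=t/(2T-t)\ge4^{-k}$. H\"older's inequality and \eqref{eq:doubling} give
\[
\varphi(t)\le\varphi(t/2)^{1-\vartheta}\varphi(T)^\vartheta\le q_{t/2}(e)^{1-\vartheta}\big(\rho(b)^2q_T(e)\big)^\vartheta\le4^Dq_t(e)\,\rho(b)^{2\cdot4^{-k}}.
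\]
We can therefore fix $r_0\in(0,1/8]$, depending only on $D$, such that
\begin{equation}\label{eq:near}
q_t(x^{-1}y)\ge\tfrac34q_t(e)\quad\text{for all $x,y\in B_{r_0}$}.
\end{equation}

Let $\Omega=B_{1/4}$, and let $q_t^\Omega(x,y)$ be the kernel of the walk killed on leaving $\Omega$. By Lemma \ref{lem:geom}(ii) with $r=1/8$, a walk started in $B_{1/8}$ leaves $\Omega$ by time $t/2$ with probability at most $32D\,2^{-k}$. A path from $x$ to $y$ in time $t$ that leaves $\Omega$ is outside $\Omega$ at some time in $[0,t/2]$ or in $[t/2,t]$. We apply the Markov property at time $t/2$, after reversing time in the second case. For $x,y\in B_{r_0}$ this gives
\[
q_t(x^{-1}y)-q_t^\Omega(x,y)\le2\cdot32D\,2^{-k}q_{t/2}(e)\le\tfrac14q_t(e).
\]
Together with \eqref{eq:near}, we obtain $q_t^\Omega(x,y)\ge\frac12q_t(e)\ge1/(2V)$ for $x,y\in B_{r_0}$.

Let $\tilde q_t(x,y)$ be the kernel of the Markov chain on the finite set $\Omega$ with jump rates $\mu(x^{-1}y)$, $x,y\in\Omega$. It is symmetric and stochastic. Moreover $\tilde q_t\ge q_t^\Omega$, because this chain suppresses the jumps at which the other one is killed. The spectral theorem and the inequality $1-e^{-ts}\le ts$ give
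\[
\sum_{x,y\in\Omega}\tilde q_t(x,y)\big(f(x)-f(y)\big)^2\le t\sum_{x,y\in\Omega}\mu(x^{-1}y)\big(f(x)-f(y)\big)^2.
\]
We restrict the left side to $x,y\in B_{r_0}$ and use $\tilde q_t(x,y)\ge1/(2V)$ and $t\le T$.
\end{proof}

\end{document}
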